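\documentclass{article}
\usepackage[a4paper,margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\Ma}{\mathrm{Ma}}
\newcommand{\K}{\mathcal{K}}

\title{Steady evaporation and condensation of a hard-sphere gas\\ in a half-space with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We construct solutions of the nonlinear half-space problem for the hard-sphere Boltzmann equation which converge to a Maxwellian at infinity. The incoming data need not be close to equilibrium and the collision kernel is not truncated. Evaporation flows exist for every Mach number in $(0,1/\sqrt5]$, and for general data the upper endpoint is optimal. Condensation flows exist for every far-field temperature, at all Mach numbers up to $4/5$ and at all Mach numbers from $2$ on. The proof applies Schauder's theorem to a linear equation with frozen collision terms, and rests on bounds in a slab which do not depend on its width.
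\end{abstract}

\section{Introduction}

In 1882 Hertz measured the rate at which mercury evaporates, and compared it with the flux of molecules predicted by kinetic theory. That rate is decided in a thin layer next to the surface, where the vapour is far from equilibrium. The same layer provides the boundary conditions for the Euler equations at an evaporating or condensing surface \cite{Sone}.

The layer is described by the density $f(x,v)\ge0$ of molecules at distance $x$ from the surface with velocity $v=(v_1,v_\perp)\in\R\times\R^2$. It solves the steady Boltzmann equation
\begin{equation}\label{eq:B}
v_1\partial_xf=Q(f)=Q^+(f)-\nu[f]f
\end{equation}
for $x>0$, with the conditions
\begin{equation}\label{eq:bc}
f(0,v)=g(v)\quad\text{for }v_1>0,\qquad
\lim_{x\to\infty}f(x,v)=M_{\rho,u,T}(v):=\frac{\rho}{(2\pi T)^{3/2}}e^{-|v-ue_1|^2/2T}.
\end{equation}
For hard spheres, with $\mathrm{d}\sigma$ the uniform probability measure on $\mathbb S^2$,
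\[
Q^+(f)(v)=\iint|v-v_*|f(v')f(v_*')\dd\sigma\dd v_*,\qquad
\nu[f](v)=\int|v-v_*|f(v_*)\dd v_*,
\]
where $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. The signed Mach number of the far field is $\Ma=u/\sqrt{5T/3}$. It is positive for evaporation and negative for condensation. The problem is to find the far fields which can be reached from a given $g$. We refer to \cite{BGS} for a survey.

The linearised problem was solved in \cite{BCN,CGS}. Ukai, Yang and Yu \cite{UYY} treated the nonlinear problem when $g$ is close to the far field. Liu and Yu \cite{LY} described the bifurcations near $\Ma=0$ and $\Ma=\pm1$, and Bernhoff and Golse \cite{BG} studied the transition from evaporation to condensation. All these results are perturbative. A physical surface emits a Maxwellian at rest, and this is close to the far field only when the flow is very slow.

Much less is known for large data. The conservation laws and the H-theorem give necessary conditions on the far field \cite{BGH,STG}. Half-space solutions have been constructed for discrete velocity models \cite{CIPS}, and by Arkeryd and Nouri \cite{ANMilne} for a truncated collision operator. For the full operator, Arkeryd and Nouri \cite{ANslab} obtained $L^1$ solutions in a slab of finite width, with prescribed weighted mass and with the incoming data prescribed up to a factor. To our knowledge, the existence of solutions of \eqref{eq:B}--\eqref{eq:bc} far from equilibrium has remained open. There are two obstacles. The conserved fluxes do not control molecules with small $v_1$, so they do not rule out cold and very dense sheets of gas. Moreover, the far field cannot be prescribed freely, and part of it has to be found together with the solution.

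Our starting point is the method by which D\"uring, Evans and Wolfram \cite{DEW} found steady states of a kinetic Elo rating model; see also \cite{EM} for a BGK equation. They freeze the nonlinear coefficients and solve the resulting linear steady problem. A weighted bound of sublinear growth yields an invariant convex set, a smoothing property yields continuity in a weak topology, and Schauder's theorem applies. No explicit state to perturb around is needed, which is what the present problem calls for. We carry this scheme out in a slab, freezing the boundary data as well as the collision terms. The main new ingredients are a pointwise bound which is uniform in the width of the slab, and boundary conditions which select the Mach number through the conserved fluxes.

Section~\ref{s:model} recalls the structure of the equation and the numerical picture. Section~\ref{s:main} contains the results and their proofs. Section~\ref{s:outlook} lists what we have not been able to prove.

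\section{The half-space problem with phase change}\label{s:model}

\subsection{Modelling}

Let $\jv=(1+|v|^2)^{1/2}$. A \emph{solution} on an interval is a Borel function $f\ge0$, even in $v_\perp$, such that $\jv^kf$ is bounded for every $k$, and such that $f(\cdot,v)$ is $C^1$ and satisfies \eqref{eq:B} whenever $v_1\ne0$. Velocities with $v_1=0$ are ignored throughout. A \emph{layer} with data $g$ and far field $M$ is a solution on $[0,\infty)$ with $f(0,v)=g(v)$ for $v_1>0$ and
\[
\lim_{x\to\infty}\sup_v\jv^k|f(x,v)-M(v)|=0\quad\text{for every }k.
\]
If $f$ is a solution, then so are $f(-x,-v_1,v_\perp)$ and $ab^3f(ax,bv)$ for $a,b>0$.

For a function $h(v)\geq0$, the fluxes of mass, momentum, energy and entropy are
\[
j[h]=\int v_1h,\qquad P[h]=\int v_1^2h,\qquad E[h]=\int v_1|v|^2h,\qquad H[h]=\int v_1h\log h.
\]
By ``the fluxes'' we mean the first three. We write $j_\pm,P_\pm,E_\pm$ for the integrals of $|v_1|h$, $v_1^2h$, $|v_1||v|^2h$ over $\{\pm v_1>0\}$, and $j_g,P_g,E_g$ for the fluxes of $g$. Then $j=j_+-j_-$, $P=P_++P_-$ and $E=E_+-E_-$. By the Cauchy--Schwarz inequality,
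\begin{equation}\label{eq:CS}
P_\pm^2\le j_\pm E_\pm,\quad\text{with strict inequality if }P_\pm>0.
\end{equation}

The fluxes are constant along a solution, and the H-theorem states that, for $x_1<x_2$,
\begin{equation}\label{eq:H}
H[f(x_2)]+\int_{x_1}^{x_2}D(f)\dd x\le H[f(x_1)],\qquad
D(f)=\frac14\iiint|v-v_*|(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}.
\end{equation}
To justify it, multiply \eqref{eq:B} by $1+\log f_\epsilon$, where $f_\epsilon=f+\epsilon e^{-|v|^2}$. Replacing $Q(f)$ by $Q(f_\epsilon)$ costs $O(\epsilon|\log\epsilon|)$, and Fatou's lemma gives \eqref{eq:H}. We will use the classical fact that a nonzero function with finite mass and energy and with $D=0$ is a Maxwellian \cite{CIP}.

For a Maxwellian $N$, the relative entropy flux is
\[
\Phi[h|N]=\int v_1\Big(h\log\frac hN-h+N\Big)\dd v.
\]
The bracket is nonnegative. Since $\Phi[h|N]-H[h]$ is an affine function of the fluxes of $h$, the function $x\mapsto\Phi[f(x)|N]$ is nonincreasing along solutions.

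\subsection{Numerical evidence}

Computations by Sone, Aoki and their collaborators, mostly for the BGK model, give the following picture when $g$ is a Maxwellian at rest \cite{Sone,BGS}. Evaporation occurs only for $0<\Ma\le1$, and $\Ma$ determines both $\rho$ and $T$. In subsonic condensation $\Ma$ and $T$ are free and determine $\rho$. In supersonic condensation all three parameters are free, provided that $\rho$ exceeds a threshold. The three parts of our main theorem have exactly these free parameters.

\section{Existence of layers}\label{s:main}

\subsection{Main results}

\begin{assumption}\label{a:g}
The function $g\ge0$ on $\{v_1>0\}$ is Borel, even in $v_\perp$ and not almost everywhere zero, and $\jv^kg$ is bounded for every $k$.
\end{assumption}

\begin{theorem}\label{t:main}
Suppose that $g$ satisfies Assumption~\ref{a:g}.
\begin{enumerate}
\item[(i)] \emph{Evaporation.} For every $m\in(0,1/\sqrt5]$ there is a layer with data $g$ and $\Ma=m$. For every $m>1/\sqrt5$ this fails for some $g$ satisfying the assumption. If $g$ is a Maxwellian at rest, it holds for every $m\in(0,3/5]$.
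\item[(ii)] \emph{Subsonic condensation.} For every $u,T$ with $-4/5\le\Ma<0$ there are $\rho>0$ and a layer with data $g$ and far field $M_{\rho,u,T}$.
\item[(iii)] \emph{Supersonic condensation.} For every $u,T$ with $\Ma\le-2$ and every sufficiently large $\rho$ there is a layer with data $g$ and far field $M_{\rho,u,T}$.
\end{enumerate}
\end{theorem}

Closer to the speed of sound we show that only two obstructions are possible. Neither appears in the computations.

\begin{theorem}\label{t:alt}
Suppose that $g$ satisfies Assumption~\ref{a:g}.
\begin{enumerate}
\item[(a)] If no layer with data $g$ has $\Ma>1$, then for every $m\in(0,1]$ there is one with $\Ma=m$. In particular, there is always a layer with data $g$ and $\Ma\ge1$.
\item[(b)] If no layer with data $0$ has $-1<\Ma<0$, then (ii) holds for all $-1<\Ma<0$ and (iii) holds for all $\Ma<-1$.
\end{enumerate}
\end{theorem}

We first work on a slab $[0,L]$. For a frozen function $f$ we consider the linear problem
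\begin{equation}\label{eq:lin}
v_1\partial_xF+s\,\nu[f]F=s\,Q^+(f),\qquad F(0,v)=b(v)\ \ (v_1>0),\qquad F(L,v)=b(v)\ \ (v_1<0).
\end{equation}
Both the boundary data $b$ and the cut-off $s\in[0,1]$ will depend on $f$. The proof has five steps.
\begin{itemize}
\item Step 1: We let $G(f)$ be the solution of \eqref{eq:lin}.
\item Step 2: A weighted estimate for $Q^+$ gives a compact convex set which $G$ maps into itself.
\item Step 3: The smoothing effect of $Q^+$ makes $G$ continuous, so $G$ has a fixed point.
\item Step 4: We bound the fixed points independently of $L$ and of the cut-off. This forces $s=1$.
\item Step 5: We let $L\to\infty$. A layer forms at each wall, and we identify its far field.
\end{itemize}

\subsubsection{The boundary data in the linear equation \eqref{eq:lin}}

\begin{defn}
A \emph{boundary rule} consists of the following.
\begin{itemize}
\item A family of Borel functions $b_\theta\ge0$ on $\R^3$, with $\theta$ in a compact set $\Theta\subset\R^n$. They are continuous in $\theta$ for each $v$, even in $v_\perp$, and satisfy $j_+[b_\theta]>0$ and $b_\theta\le B_k\jv^{-k}$ for all $k$.
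\item A parameter $\theta(f)\in\Theta$ which is a continuous function of the outgoing fluxes $(j_-,P_-,E_-)[f(0)]$ and $(j_+,P_+,E_+)[f(L)]$.
\end{itemize}
The rule is \emph{admissible} if there is $C_0$ such that, for all $L>0$ and $s\in[0,1]$, every solution of $v_1\partial_xf=sQ(f)$ on $[0,L]$ with incoming data $b_{\theta(f)}$ satisfies
\begin{equation}\label{eq:adm}
C_0^{-1}\le j\le C_0,\qquad C_0^{-1}\le E\le C_0,\qquad P\le C_0.
\end{equation}
\end{defn}

The gas therefore always flows to the right. It evaporates at $x=0$ and condenses at $x=L$. Steps 1--4 prove the following result.

\begin{prop}\label{p:slab}
For every admissible rule and every $L>0$ there is a solution $f$ of \eqref{eq:B} on $[0,L]$ with incoming data $b_{\theta(f)}$. It satisfies
\begin{equation}\label{eq:unif}
f\le C_k\jv^{-k}\ \text{ for all }k,\qquad \nu[f]\ge c\jv,
\end{equation}
with positive constants which depend only on $C_0$ and the sequence $(B_k)$.
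\end{prop}

\subsubsection{Spaces and properties of the gain term}

Let $\mathcal B_R=\{h:0\le h\le R\jv^{-5}\text{ a.e.}\}$. This is a compact convex subset of $H^{-1}(\R^3)$, and on it convergence in $H^{-1}$ is the same as weak convergence in $L^2$. For $h\in\mathcal B_R$ with $\int h\ge r>0$ we have
\begin{equation}\label{eq:nu}
c(r,R)\jv\le\nu[h](v)\le\pi^2R\jv.
\end{equation}
The upper bound follows from $|v-v_*|\le\jv\langle v_*\rangle$. For the lower bound, note that $\nu[h]\ge r|v|-CR$, and that a small ball around $v$ carries mass at most $r/2$.

We use two classical formulas for the gain term \cite{Carleman,CIP}:
\begin{align}
\int Q^+(h)\varphi\dd v&=\iint hh_*|v-v_*|\int\varphi(v')\dd\sigma\dd v\dd v_*,\label{eq:weak}\\
Q^+(h)(v)&=\frac1\pi\int\frac{h(v')}{|v-v'|}\int_{\Sigma(v,v')}h(v_*')\dd v_*'\dd v'.\label{eq:carl}
\end{align}
Here $\Sigma(v,v')$ is the plane through $v$ orthogonal to $v-v'$. Let $\Pi(h)$ be the supremum of $\int_\Sigma h$ over all planes $\Sigma$ not parallel to $\{v_1=0\}$. In the next lemma, part (a) is a form of the compactness of $Q^+$ found by Lions \cite{Lions}. Parts (b) and (c) go back to Carleman and Arkeryd \cite{Carleman,Arkeryd}, and plane integrals were used for steady problems by Maslova \cite{Maslova}.

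\begin{lem}\label{l:gain}
Let $h,h_n\in\mathcal B_R$.
\begin{enumerate}
\item[(a)] If $h_n\rightharpoonup h$ and $v_n\to v$, then $Q^+(h_n)(v_n)\to Q^+(h)(v)$ and $\nu[h_n](v_n)\to\nu[h](v)$.
\item[(b)] $\Pi(Q^+(h))\le(\int h)^2$ and $Q^+(h)\le\Pi(h)^2$.
\item[(c)] If $h\le A\jv^{-k}$ with $k\ge6$, then $Q^+(h)\le RA\jv^{1-k}\big(C/k+C_k/\jv\big)$, where $C$ is universal.
\item[(d)] For $k\ge0$,
\[
\int Q^+(h)\,|v|^k\,|v_1|^{-1/2}|v|^{-1/2}\dd v\le C_k\int h\dd v\int|v|^kh\dd v.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) The claim for $\nu$ is immediate. For $Q^+$, translating and enlarging $R$ reduces us to $v_n=v=0$. Let $\mathcal Rh(\omega)=\int_{\omega^\perp}h$ for $\omega\in\mathbb S^2$. The Fourier slice theorem and a density argument in $L^1\cap L^2$ give
\[
\|\mathcal R(h_n-h)\|_{L^1(\mathbb S^2)}\le C\int|\hat h_n-\hat h|\,|\xi|^{-2}\dd\xi.
\]
The right side tends to zero, because $\hat h_n-\hat h$ tends to zero pointwise and is bounded in $L^2\cap L^\infty$. By \eqref{eq:carl}, $\pi Q^+(h_n)(0)=\int h_n(w)|w|^{-1}\mathcal Rh_n(w/|w|)\dd w$. Since $\int_0^\infty th_n(t\omega)\dd t\le CR$, we may replace $\mathcal Rh_n$ by the bounded function $\mathcal Rh$, with an error $o(1)$. Weak convergence then gives the claim.

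(b) For a unit vector $\omega$, the variable $v'\cdot\omega$ is uniformly distributed on an interval of length $|v-v_*|$. By \eqref{eq:weak}, the integral of $Q^+(h)$ over $\{v\cdot\omega=p\}$ is thus at most $(\int h)^2$ for almost every $p$. As $Q^+(h)$ is continuous by (a), Fatou's lemma extends this to every $p$. Next, $\int h(v')|v-v'|^{-1}\dd v'$ is twice the average of $\int_\Sigma h$ over the planes through $v$. So \eqref{eq:carl} gives $Q^+(h)\le\frac2\pi\Pi(h)^2$.

(c) By the symmetry $\sigma\mapsto-\sigma$ we may restrict \eqref{eq:carl} to $|v'|\le|v'_*|$, at the cost of a factor $2$. Then $|v_*'|^2\ge d^2:=\max(|v|^2-|v'|^2,|v|^2/2)$, and the inner integral is at most $2\pi A\langle d\rangle^{2-k}/(k-2)$. If $|v'|^2\le\jv^2/k$, then $\langle d\rangle^{2-k}\le2\jv^{2-k}$. Otherwise we use $\langle d\rangle^{2-k}\le2^{k/2}\jv^{2-k}$ and $h(v')\le R\sqrt k\jv^{-1}\langle v'\rangle^{-4}$. In both cases we conclude with $\int\langle v'\rangle^{-4}|v-v'|^{-1}\dd v'\le C/\jv$.

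(d) The point $v'$ is uniformly distributed on a sphere of radius $a=|v-v_*|/2$. The events $|v_1'|<t$ and $|v'|<t$ have probability at most $t/a$ and $t^2/a^2$ respectively. By H\"older's inequality,
\[
\int|v_1'|^{-1/2}|v'|^{-1/2}\dd\sigma\le\Big(\int|v_1'|^{-3/4}\dd\sigma\Big)^{2/3}\Big(\int|v'|^{-3/2}\dd\sigma\Big)^{1/3}\le\frac Ca.
\]
This cancels the factor $|v-v_*|$ in \eqref{eq:weak}. Finally, $|v'|^k\le2^{k/2}(|v|^k+|v_*|^k)$.
\end{proof}

\subsection{The fixed point argument in a slab}

Fix an admissible rule, a width $L$, and a number $R\ge B_5$ to be chosen later.

\subsubsection{Definition of the map $G$}

Set
\[
r=\min_{\theta\in\Theta}\int_{v_1>0}b_\theta(v)e^{-\pi^2RL\jv/v_1}\dd v>0.
\]
Given an integer $k_0\ge7$ and numbers $A_k\ge B_k$, let $\K$ be the set of $f\in C([0,L];H^{-1})$ which are even in $v_\perp$ and satisfy, for all $x,x'$, all integers $k\ge k_0$ and almost every $v$,
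\[
f(x)\in\mathcal B_R,\qquad \int f(x)\ge r,\qquad f(x)\le A_k\jv^{-k},\qquad
|v_1|\,|f(x)-f(x')|\le\pi^2R^2\jv^{-4}|x-x'|.
\]
This set is closed and convex, and it contains each $b_\theta$. The first and last conditions make it equicontinuous with values in $L^2$. Hence it is compact, by the Arzel\`a--Ascoli theorem.

For $f\in\K$ we define a cut-off in the manner of Schaefer \cite{Schaefer}:
\[
\mathcal N(f)=\sup_{x,v}\jv^5\frac{Q^+(f)}{\nu[f]},\qquad s(f)=\min\big\{1,(2-2\mathcal N(f)/R)^+\big\}.
\]
By Lemma~\ref{l:gain}(a), $Q^+(f)$ and $\nu[f]$ are continuous in $(x,v)$. For each $v$ with $v_1\ne0$, problem \eqref{eq:lin} with $s=s(f)$ and $b=b_{\theta(f)}$ is thus a linear ordinary differential equation with a unique solution. We call it $G(f)$. For $v_1>0$,
\begin{equation}\label{eq:duh}
G(f)(x,v)=b(v)e^{-\frac s{v_1}\int_0^x\nu[f]}+\frac s{v_1}\int_0^xe^{-\frac s{v_1}\int_{x'}^x\nu[f]}\,Q^+(f)(x',v)\dd x',
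\end{equation}
and for $v_1<0$ the analogous formula starts from $x=L$.

\subsubsection{An invariant set for $G$}

\begin{prop}\label{p:inv}
The numbers $k_0$ and $A_k$ can be chosen so that $G(\K)\subset\K$.
\end{prop}

\begin{proof}
Let $f\in\K$ and $F=G(f)$. If $s(f)=0$, then $F=b\in\K$. Otherwise $Q^+(f)/\nu[f]\le R\jv^{-5}$. Formula \eqref{eq:duh} shows that
\[
F(x,v)\le\max\Big\{b(v),\ \sup_{x'}\frac{Q^+(f)}{\nu[f]}(x',v)\Big\},
\]
so $F(x)\in\mathcal B_R$. The bound $\int F\ge r$ follows from the first term in \eqref{eq:duh} and from \eqref{eq:nu}. The Lipschitz bound follows from \eqref{eq:lin} and \eqref{eq:nu}. Evenness is preserved.

By Lemma~\ref{l:gain}(c),
\begin{equation}\label{eq:tail}
\frac{Q^+(f)}{\nu[f]}\le\frac R{c(r,R)}\Big(\frac Ck+\frac{C_k}\jv\Big)A_k\jv^{-k}.
\end{equation}
There are $k_0$ and numbers $V_k\geq1$, independent of $(A_k)$, such that the right side is at most $A_k\jv^{-k}$ when $k\ge k_0$ and $\jv\ge V_k$. Take $A_k=\max(B_k,RV_k^k)$. For $\jv\le V_k$ we then have $R\jv^{-5}\le A_k\jv^{-k}$. Thus $F\le A_k\jv^{-k}$ everywhere.
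\end{proof}

\subsubsection{Continuity of $G$}

\begin{prop}\label{p:cont}
The map $G:\K\to\K$ is continuous.
\end{prop}

\begin{proof}
Let $f_n\to f$ in $\K$. By Lemma~\ref{l:gain}(a), $Q^+(f_n)\to Q^+(f)$ and $\nu[f_n]\to\nu[f]$ locally uniformly in $(x,v)$. Together with \eqref{eq:nu} and \eqref{eq:tail}, this gives $s(f_n)\to s(f)$. The outgoing fluxes converge because $k_0\ge7$, so $\theta(f_n)\to\theta(f)$. By \eqref{eq:duh}, $G(f_n)\to G(f)$ pointwise. Since $\K$ is compact, the convergence holds in $\K$.
\end{proof}

\subsubsection{Bounds which do not depend on the width}

The central estimate of the paper is the following.

\begin{prop}\label{p:apriori}
Let $f$ be a solution of \eqref{eq:B} on an interval $[0,L]$. Suppose that it satisfies \eqref{eq:adm} and that its incoming data $b$ satisfy $b\le B_k\jv^{-k}$ for all $k$. Then \eqref{eq:unif} holds, with constants depending only on $C_0$ and $(B_k)$.
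\end{prop}

In the three lemmas below $f$ is such a solution, and all constants have this dependence. We write $m_k(x)=\int|v|^kf\dd v$, $\rho=m_0$ and $u=j/\rho$. Since $j^2\le\rho P$, we have $\rho\ge c$ and $0<u\le C$. The mean velocity is $ue_1$ by evenness, so Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\nu[f]\ge\rho|v-ue_1|\ge\rho|v_\perp|.
\end{equation}
By \eqref{eq:adm}, the outgoing energy fluxes at both walls are bounded. Applying $-f\log f\le|v|^2f+e^{-|v|^2}$ to the outgoing molecules, we get $H[f(0)]\le C$ and $H[f(L)]\ge-C$. Therefore
\begin{equation}\label{eq:ent}
\sup_xH[f(x)]\le C,\qquad\int_0^LD(f)\dd x\le C.
\end{equation}
As in \cite{ANslab}, we use the mass variable $y=\int_0^x\rho\in[0,\ell]$, in which the equation reads $v_1\partial_yf=Q(f)/\rho$. The idea of using the entropy production against concentration also comes from that work.

\begin{lem}\label{l:short}
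We have $\sup m_2\le C$. Moreover, for each $k\ge0$ there is $d_k\in(0,1]$ with the following property. If every subinterval of $[0,\ell]$ of length $d_k$ contains a point at which $m_k\le K$, then $\sup m_k\le4K+C_k$.
\end{lem}

\begin{proof}
For $0<z\le1$, the inequality $|v|\le|v_1|+|v_\perp|$ gives
\[
|v_1|^{-1}e^{-z|v_\perp|/|v_1|}\le e\,|v_1|^{-1}e^{-z|v|/|v_1|}\le e\,z^{-1/2}|v_1|^{-1/2}|v|^{-1/2}.
\]
Let $y_-\le y\le y_+$ be points of $[0,\ell]$ with $|y-y_\pm|\le d\le1$. Integrate the equation from $y_-$ when $v_1>0$ and from $y_+$ when $v_1<0$, and use \eqref{eq:jensen}. By Lemma~\ref{l:gain}(d), the gain term contributes at most $C_k\int_{y_-}^{y_+}|y-y'|^{-1/2}m_k(y')\dd y'$ to $m_k(y)$. Hence
\begin{equation}\label{eq:short}
m_k(y)\le\sum_\pm\int_{\mp v_1>0}|v|^kf(y_\pm,v)\,e^{-|y-y_\pm||v_\perp|/|v_1|}\dd v+C_k'\sqrt d\,\sup m_k.
\end{equation}
Choose $d=d_k$ with $C_k'\sqrt{d_k}\le1/2$. The last term can then be absorbed, since $\sup m_k$ is finite.

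If $y$ is within $d_k$ of an endpoint, we take that endpoint as the corresponding $y_\pm$, and the integral is bounded by the data. Otherwise we choose $y_\pm$ with $m_k(y_\pm)\le K$. This proves the second claim. For the first, we take instead $y_\pm=y\pm d_2$ away from the endpoints. Since $|v|^2e^{-d_2|v_\perp|/|v_1|}\le(1+d_2^{-2})v_1^2$, the corresponding integrals are at most $CP$.
\end{proof}

\begin{lem}\label{l:mom}
For every $k\ge0$ we have $\sup m_k\le C_k$.
\end{lem}

\begin{proof}
\emph{High moments.} Let $k\ge4$. We use Povzner's inequality in Bobylev's form \cite{Bobylev}. Put $w=|v|^2+|v_*|^2$. The variable $|v'|^2$ is uniformly distributed on a subinterval of $[0,w]$ centred at $w/2$. By convexity,
\[
\int(|v'|^k+|v_*'|^k)\dd\sigma\le\frac4{k+2}w^{k/2}\le\frac23w^{k/2}.
\]
Let $a_1\ge a_2$ be the numbers $|v|,|v_*|$ in decreasing order. Treating the cases $a_2\le\epsilon_ka_1$ and $a_2>\epsilon_ka_1$ separately, with $\epsilon_k$ small, we find
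\[
|v-v_*|\int\big(|v'|^k+|v_*'|^k-|v|^k-|v_*|^k\big)\dd\sigma\le-\tfrac18a_1^{k+1}+C_ka_1^{k-1}a_2^2.
\]
Thus $\int Q(f)|v|^k\le-\frac1{16}\rho m_{k+1}+C_km_2m_{k-1}$. Now $\rho\ge c$ and $m_2\le C$, and H\"older's inequality gives $m_{k-1}\le C_km_{k+1}^{(k-3)/(k-1)}$. So $J=\int v_1|v|^kf$ satisfies
\[
\partial_yJ\le-\tfrac1{32}m_{k+1}+C_k,\qquad|J|\le m_{k+1},\qquad J(0)\le C_k,\qquad J(\ell)\ge-C_k.
\]
Multiplying by $e^{-|y-y_0|/64}$ and integrating by parts gives $\int_0^\ell e^{-|y-y_0|/64}m_{k+1}\dd y\le C_k$ for every $y_0$. Lemma~\ref{l:short} then bounds $\sup m_{k+1}$. By interpolation, all moments of order at least $2$ are bounded.

\emph{The density.} We claim that
\begin{equation}\label{eq:cold}
D(f)\ge c\rho\log\rho\quad\text{wherever }\rho\ge C.
\end{equation}
We have $m_3\ge E\ge C_0^{-1}$. Velocities outside the shell $\{\eta\le|v|\le1/\eta\}$ contribute at most $\eta(m_2+m_4)$ to $m_3$. So for a fixed small $\eta$ the shell carries mass at least $\eta^3E/2$. The ball $\{|v|\le\eta/10\}$ carries mass at least $\rho-100m_2/\eta^2$, which exceeds $\rho/2$ for large $\rho$. Consider the set of collisions
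\[
\Omega=\{(v,v_*,\sigma):\ \eta\le|v|\le1/\eta,\ \ |v_*|\le\eta/10,\ \ |\sigma\cdot v|\le|v|/2\}.
\]
Then $W:=\int_\Omega|v-v_*|ff_*\ge c\rho$. On $\Omega$, both $|v'|$ and $|v_*'|$ are at least $|v|/2-|v_*|\ge\eta/3$. Exchanging pre- and post-collisional velocities therefore gives
\[
W':=\int_\Omega|v-v_*|f'f_*'\le\iint_{|v|,|v_*|\ge\eta/3}|v-v_*|ff_*\le2(3/\eta)^3m_2^2\le C.
\]
The function $(p,q)\mapsto(p-q)\log(p/q)$ is nonnegative, convex and homogeneous of degree one. By Jensen's inequality, $4D(f)\ge(W-W')\log(W/W')$, which proves \eqref{eq:cold}.

By \eqref{eq:ent} and \eqref{eq:cold}, for large $K$,
\[
|\{y:\rho>K\}|=\int_{\{\rho>K\}}\rho\dd x\le\frac C{\log K}.
\]
We fix $K$ so that this is less than $d_0$, and apply Lemma~\ref{l:short} with $k=0$. The moments of order between $0$ and $2$ follow by interpolation.
\end{proof}

Let $\delta=\min_x\int|v-ue_1|f\dd v$, so that $0<\delta\le C$. The triangle inequality gives $\nu[f]\ge\delta-\rho|v-ue_1|$. Combining this with \eqref{eq:jensen}, we obtain
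\begin{equation}\label{eq:delta}
\nu[f]\ge\max\{\delta/2,\ \rho|v-ue_1|\}.
\end{equation}

\begin{lem}\label{l:sup}
For every $k\geq0$ we have $\jv^kf\le C_k\delta^{-4}$.
\end{lem}

\begin{proof}
Let $f_k=\jv^kf$, $Z=\sup f_k<\infty$ and $\Pi=\sup_x\Pi(f_k(x))$. Since $\jv\le\langle v'\rangle\langle v_*'\rangle$, we have $\jv^kQ^+(f)\le Q^+(f_k)$. By \eqref{eq:delta},
\begin{equation}\label{eq:mild}
f_k(x,v)\le\jv^kb(v)+\int_0^L\frac1{|v_1|}e^{-\delta|x-x'|/2|v_1|}\,\jv^kQ^+(f)(x',v)\dd x'.
\end{equation}
Lemma~\ref{l:gain}(b) gives $Z\le C+4\Pi^2/\delta$.

To bound $\Pi$, let $\Sigma$ be a plane which meets $\{v_1=0\}$ in a line. On $\Sigma$, the quantity $|v_1|$ is a constant multiple of the distance to this line. For $i\ge0$ let $\Sigma_i=\Sigma\cap\{2^i\le\jv<2^{i+1}\}$ and $\epsilon_i=4^{-i}/(2+Z)$. The points of $\Sigma_i$ within distance $\epsilon_i$ of the line have area at most $2^{i+3}\epsilon_i$. They contribute at most $8\cdot2^{-i}$ to $\int_\Sigma f_k$.

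On the rest of $\Sigma_i$, the value of $|v_1|$ lies in an interval $[t_0,t_1]$ with $t_1/t_0\le1+2^{i+2}/\epsilon_i$. Splitting the integral at $\delta|z|=t_0$ and $\delta|z|=2t_1$, we see that
\[
\int_\R\ \sup_{t_0\le t\le t_1}\frac1te^{-\delta|z|/2t}\dd z\le\frac C\delta\Big(1+\log\frac{t_1}{t_0}\Big)\le\frac C\delta\big(i+\log(2+Z)\big).
\]
By Lemmas~\ref{l:gain}(b) and \ref{l:mom}, for every $x'$,
\[
\int_{\Sigma_i}\jv^kQ^+(f)\le2^{-i}\int_\Sigma Q^+(f_{k+1})\le C_k2^{-i}.
\]
We integrate \eqref{eq:mild} over this part of $\Sigma_i$ and sum over $i$. The result is $\Pi\le C_k\delta^{-1}\log(2+Z)$. Hence
\[
Z\le C_k\delta^{-3}\log^2(2+Z)\le C_k\delta^{-3}(1+Z)^{1/4},
\]
and this sublinear inequality gives $Z\le C_k\delta^{-4}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:apriori}]
By \eqref{eq:delta} and Lemma~\ref{l:sup}, it is enough to show that $\delta\ge c$. Suppose $\delta<1$, and work at a point $x$ where the minimum defining $\delta$ is attained. For $v_1>0$ we use $f\log f\ge f\log\psi-\psi$ with $\psi=\delta^{-3/2}e^{-|v-ue_1|/\sqrt\delta}$. We have $\int|v_1|\psi\le C$. The Cauchy--Schwarz inequality and Lemma~\ref{l:mom} give $\int|v_1||v-ue_1|f\le C\sqrt\delta$. Thus
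\[
\int_{v_1>0}v_1f\log f\ge\tfrac32j\log(1/\delta)-C.
\]
For $v_1<0$ we have $|v_1|\le|v-ue_1|$, because $u>0$. So by Lemma~\ref{l:sup},
\[
\int_{v_1<0}v_1f\log f\ge-\delta\log(C\delta^{-4})\ge-C.
\]
Adding the two bounds and using \eqref{eq:ent}, we get $\log(1/\delta)\le C$.
\end{proof}

Schauder's theorem states that a continuous map of a nonempty compact convex subset of a Banach space into itself has a fixed point. We can now apply it.

\begin{proof}[Proof of Proposition~\ref{p:slab}]
By Propositions~\ref{p:inv} and \ref{p:cont}, $G$ has a fixed point $f$. The representative given by \eqref{eq:duh} solves $v_1\partial_xf=sQ(f)$, with $s=s(f)$ and data $b_{\theta(f)}$. So \eqref{eq:adm} holds. If $s>0$, Proposition~\ref{p:apriori} applied to $f(x/s,v)$ gives \eqref{eq:unif}. If $s=0$, then $f=b_{\theta(f)}\in\mathcal B_{B_5}$ and $\int f\ge j^2/P$, so \eqref{eq:unif} follows from \eqref{eq:nu}. In both cases Lemma~\ref{l:gain}(c) gives $\mathcal N(f)\le C_*$, with $C_*$ independent of $R$ and $L$. Choosing $R=\max(B_5,2C_*)$ at the outset, we obtain $s=1$.
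\end{proof}

\subsection{From the slab to the half-space}

\subsubsection{Maxwellians with given fluxes}

From now on all Maxwellians $M_{\rho,u,T}$ have $u>0$. We call $S=u^2/T=\frac53\Ma^2$ the \emph{ratio} of $M$, so that $S=5/3$ is sonic. The fluxes are $j=\rho u$, $P=\rho(u^2+T)$ and $E=\rho u(u^2+5T)$. Thus $M$ is determined by $(j,E,S)$, and
\[
\frac{jE}{P^2}=\kappa(S):=\frac{S(S+5)}{(S+1)^2}.
\]
The function $\kappa$ increases from $0$ to $25/16$ on $(0,5/3]$, with $\kappa(1/3)=1$, and then decreases to $1$. Two distinct Maxwellians therefore have the same fluxes exactly when they have the same $j,E$ and their ratios are
\[
S\in(1/3,5/3)\qquad\text{and}\qquad S^*=\frac{S+5}{3S-1}.
\]
We denote such a Rankine--Hugoniot pair by $M,M^*$. Using $H=j\big(\log(\rho(2\pi T)^{-3/2})-\frac32\big)$, we find
\begin{equation}\label{eq:jump}
H[M^*]-H[M]=j\Delta(S),\qquad\Delta(S)=\frac32\log\frac4{3S-1}-\frac52\log\frac{S+5}{4S}.
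\end{equation}
Here $\Delta(5/3)=0$ and $\Delta'(S)=-(3S-5)^2/\big(2S(S+5)(3S-1)\big)$. So $\Delta$ is positive and decreasing on $(1/3,5/3)$.

\begin{lem}\label{l:max}
Let $M,M'$ be Maxwellians with ratios $S,S'$ and mass fluxes $j,j'$. Set $\Gamma(S,S')=\min_{t>0}\Psi(t)$, where
\[
\Psi(t)=\frac{S+5}2t^2-\sqrt{\frac{S'}S}\,(S+1)t-4\log t+\frac12\log\frac{S'}S+\frac{S'-3}2.
\]
\begin{enumerate}
\item[(a)] $\Phi[M|M']\ge j\,\Gamma(S,S')$ and $\Phi[M|M']\ge j'(1-e^{-\Gamma(S,S')})$.
\item[(b)] $\partial_S\Gamma(S,S')$ has the sign of $(3S-5)(S-S')$. Also $\Gamma(S,S)=0$, and $\Gamma(S^*,S)=\Delta(S)$ for $1/3<S<5/3$.
\item[(c)] If $M\ne M'$ have the same $j$ and $E$, and $S,S'\le5/3$, then $\Phi[M|M']<0$.
\item[(d)] $j_-[M]\le j\,\omega(S)$, where $\omega(S)=e^{-S/2}/\big((1+S)\sqrt{2\pi S}\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Gaussian integration gives
\[
\Phi[M|M']=j\log(j/j')-j+j'+j\Psi\big(\sqrt{T/T'}\big).
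\]
The first three terms have a nonnegative sum, which gives the first bound. Replacing $\Psi$ by $\Gamma$ and minimising over $j$ gives the second.

(b) The function $\Psi$ is strictly convex. Its minimiser $t_0$ solves $(S+5)t_0^2-\sqrt{S'/S}(S+1)t_0=4$. Using this relation to eliminate $S'$ from $\partial_S\Psi$, we get
\[
\partial_S\Gamma=\frac{(3S-5)(1-t_0^2)}{2S(S+1)}.
\]
Since $\Psi'(1)=(S+1)(1-\sqrt{S'/S})$, the number $1-t_0$ has the sign of $S-S'$. At $t=\sqrt{T/T'}$ we have $t\Psi'(t)=(E[M]-u'P[M])/(jT')-4$, which vanishes if $M$ and $M'$ have the same fluxes. In that case $j\Gamma=\Phi[M|M']=H[M]-H[M']$. This gives the two stated values.

(c) By scaling we may take $j=E=1$. As functions of the ratio,
\[
P=\kappa(S)^{-1/2},\qquad q:=u/T=\sqrt{S(S+5)},\qquad H=2\log(S+5)-\tfrac12\log S+\text{const},
\]
and one checks that $\mathrm dH/\mathrm dS=q\,\mathrm dP/\mathrm dS$. Now $\Phi[M|M']=H(S)-H(S')-q(S')(P(S)-P(S'))$. Its derivative in $S$ is $(q(S)-q(S'))\,\mathrm dP/\mathrm dS$. Since $q$ increases and $P$ decreases on $(0,5/3]$, it has a strict maximum there at $S=S'$, equal to zero.

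(d) This follows from the Mills ratio bound $\int_a^\infty e^{-z^2/2}\dd z\ge ae^{-a^2/2}/(1+a^2)$ with $a=\sqrt S$.
\end{proof}

\subsubsection{The limit of wide slabs}

\begin{prop}\label{p:limit}
Fix an admissible rule. Along some sequence $L\to\infty$, the parameters and fluxes of the solutions in Proposition~\ref{p:slab} converge to limits $\theta$ and $(j,P,E)$ with the following properties.
\begin{enumerate}
\item[(a)] There is a layer with data $b_\theta|_{v_1>0}$ and far field $M^0$.
\item[(b)] There is a solution on $(-\infty,0]$ with data $b_\theta|_{v_1<0}$ at $x=0$, which satisfies \eqref{eq:unif} and tends to a Maxwellian $M^1$ at $-\infty$. Its mirror image is a condensation layer.
\item[(c)] Both $M^0$ and $M^1$ have fluxes $(j,P,E)$, and $H[M^1]\le H[M^0]$.
\item[(d)] Suppose that the left data of the rule are restrictions of Maxwellians $N_\theta$ depending continuously on $\theta$. Then $\Phi[M^1|N_\theta]\le0$. If instead this is true of the right data, then $\Phi[M^0|N_\theta]\ge0$.
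\end{enumerate}
\end{prop}

The proof uses the following lemma and its mirror image.

\begin{lem}\label{l:comp}
\begin{enumerate}
\item[(a)] Let $f_n$ be solutions which satisfy \eqref{eq:unif} uniformly. Suppose that their intervals exhaust $\R$, or that they exhaust $[0,\infty)$ and the incoming data at $0$ converge pointwise. Then a subsequence converges pointwise to a solution satisfying \eqref{eq:unif}.
\item[(b)] Every solution on $[0,\infty)$ which satisfies \eqref{eq:unif} and has $j>0$ is a layer.
\end{enumerate}
\end{lem}

\begin{proof}
(a) As for $\K$, a subsequence converges in $H^{-1}$, locally uniformly in $x$. By Lemma~\ref{l:gain}(a), $Q^+(f_n)$ and $\nu[f_n]$ converge locally uniformly. Express $f_n(x,v)$ by Duhamel's formula, starting from the wall or from a point at distance $d$ upstream. Since $\nu/|v_1|\ge c$, the initial term in the second case is at most $Ce^{-cd}$, and $d$ is arbitrary. Hence $f_n(x,v)$ converges, and the limit is a solution.

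(b) The function $H[f(x)]$ is bounded and monotone, so it has a limit $H_\infty$. By (a), any sequence of translates $f(\cdot+x_n)$ with $x_n\to\infty$ has a subsequence converging to a solution on $\R$. By dominated convergence this solution has $H\equiv H_\infty$. By \eqref{eq:H} it is a Maxwellian for almost every $x$, and by \eqref{eq:B} it is then independent of $x$. By \eqref{eq:jump}, the fluxes and $H_\infty$ determine this Maxwellian $M$. So $f(x)\to M$ pointwise. Finally,
\[
v_1\partial_x(f-M)+\nu[f](f-M)=Q^+(f)-\nu[f]M.
\]
As $x\to\infty$ the right side tends to zero uniformly in $v$, by Lemma~\ref{l:gain}(a) and (c). Duhamel's formula gives $f(x)\to M$ uniformly. Interpolation with \eqref{eq:unif} adds the weights.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:limit}]
Let $f_L$ be the slab solutions. Parts (a) and (b) follow from Lemma~\ref{l:comp}, applied to $f_L$ and to $f_L(L+\cdot)$. By dominated convergence, the fluxes, $H$ and $\Phi$ pass to the limit. For $L>2x$ we have $H[f_L(L-x)]\le H[f_L(x)]$. Letting $L\to\infty$ and then $x\to\infty$ gives (c). If $f_L(0,v)=N(v)$ for $v_1>0$, then $\Phi[f_L(0)|N]\le0$, and so $\Phi[f_L(x)|N]\le0$ for every $x$. If $f_L(L,v)=N(v)$ for $v_1<0$, then likewise $\Phi[f_L(x)|N]\ge0$. The same two limits give (d).
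\end{proof}

\subsubsection{Boundary rules which select the Mach number}

Fix a target ratio $S_0>0$ and write $\kappa_0=\kappa(S_0)$. Let $N_{\alpha,\beta}$ be the Maxwellian with ratio $S_0$, $j=\alpha$ and $E=\beta$. By scaling, it has
\[
j_-=\gamma_1\alpha,\quad j_+=(1+\gamma_1)\alpha,\quad E_-=\gamma_2\beta,\quad E_+=(1+\gamma_2)\beta,\quad P_\pm=c_\pm\sqrt{\alpha\beta},
\]
with positive constants depending only on $S_0$. Let $\check g(v)=g(-v_1,v_\perp)$, let $j_0,E_0>0$, and let $B$ be large. At the left wall we use one of the following data.
\begin{itemize}
\item[(L1)] The function $g$.
\item[(L2)] The Maxwellian $N_{\alpha,\beta}$, where
\[
(1+\gamma_1)\alpha=\min\{B,\ j_0+j_-[f(0)]\},\qquad(1+\gamma_2)\beta=\min\{B,\ E_0+E_-[f(0)]\}.
\]
\end{itemize}
At the right wall we use one of the following, where $j_+,P_+,E_+$ are evaluated at $f(L)$.
\begin{itemize}
\item[(R1)] The function $\lambda\check g$, where $\lambda$ is the point of $[0,B]$ nearest to the zero of
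\[
\phi(\lambda)=\sqrt{(j_+-\lambda j_g)^+(E_+-\lambda E_g)^+}-\sqrt{\kappa_0}\,(P_++\lambda P_g).
\]
\item[(R2)] The Maxwellian $N_{\alpha,\beta}$, where $\alpha$ and $\beta$ are the points of $[1/B,B]$ nearest to $j_+/(1+\gamma_1)$ and $E_+/(1+\gamma_2)$.
\item[(R3)] The function $\lambda\check g$, with a fixed $\lambda\in[0,1]$.
\end{itemize}
The function $\phi$ decreases strictly from $+\infty$ to $-\infty$ on $\R$. Its zero is therefore unique and depends continuously on the outgoing fluxes.

\begin{prop}\label{p:rules}
For large $B$ the rules (L1,R1), (L1,R2), (L2,R1) and (L2,R3) are admissible, the last one uniformly in $\lambda$. Their solutions have the following properties.
\begin{itemize}
\item Under (R1), $jE\le\kappa_0P^2$, with equality if $\lambda>0$.
\item Under (R2), $j=\alpha$ and $E=\beta$.
\item Under (L2), $j=j_0$ and $E=E_0$.
\end{itemize}
\end{prop}

\begin{proof}
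Take $B>\max(1,j_0,E_0)$. The constants below do not depend on $B$. Under (L1) we have $j\le j_g$, $E\le E_g$ and $P\ge P_g$. Under (L2) we have $j\le j_0$, $E\le E_0$ and $\alpha,\beta\ge c$, so that $P\ge c_+\sqrt{\alpha\beta}\ge c$.

Consider (R1). If $\lambda>0$, then $\phi(\lambda)\ge0$. Hence $j,E>0$ and $jE\ge\kappa_0P^2$, with equality if $\lambda<B$. If $\lambda=0$, then $\phi(0)\le0$ and $(j,P,E)=(j_+,P_+,E_+)$. By \eqref{eq:CS}, $P^2<jE\le\kappa_0P^2$. In both cases $j,E>0$ and $jE\ge\min(1,\kappa_0)P^2$. With the bounds from the left wall, this gives \eqref{eq:adm}. Also $\lambda P_g\le P\le C$, so $\lambda<B$ when $B$ is large.

Under (R3) we have $j_+\le j_0+j_g$ and $E_+\le E_0+E_g$, so $P\le C$ by \eqref{eq:CS}. Thus $P\le C$ for both rules containing (L2). It follows that $\alpha,\beta\le C$. For large $B$, neither minimum in (L2) is then equal to $B$, and so $j=j_0$ and $E=E_0$.

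Under (R2) we have $j_+=j+\gamma_1\alpha\le j_g+\gamma_1\max\{1,j_+/(1+\gamma_1)\}$. Hence $j_+\le C$, and similarly $E_+\le C$. For large $B$ this gives $\alpha,\beta\le C$, $j_+\le(1+\gamma_1)\alpha$ and $E_+\le(1+\gamma_2)\beta$. By \eqref{eq:CS}, $P_g\le P\le C\sqrt{\alpha\beta}$, so $\alpha,\beta\ge c$. For large $B$ both parameters thus lie in the interior of $[1/B,B]$. Then $j=j_+-\gamma_1\alpha=\alpha$ and $E=\beta$, and \eqref{eq:adm} follows.
\end{proof}

\subsubsection{Two far fields which cannot occur}

The next lemma is an explicit case of the entropy method of \cite{BGH,STG}.

\begin{lem}\label{l:no}
\begin{enumerate}
\item[(a)] No layer with data $0$ has $-4/5\le\Ma<0$.
\item[(b)] If $g$ is a Maxwellian at rest, no evaporation layer with data $g$ has ratio $S\ge7$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We pass to the mirror image. The far field $M$ then has $u>0$ and $S\le16/15$. The trace $h$ at the wall vanishes for $v_1<0$ and has the fluxes of $M$. By \eqref{eq:CS}, $\kappa(S)>1$, so $S>1/3$ and $M^*$ exists. By Lemma~\ref{l:max}(d) and the monotonicity of $\Phi$,
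\[
-j\omega(S^*)\le-j_-[M^*]\le\Phi[h|M^*]\le\Phi[M|M^*]=-j\Delta(S).
\]
Hence $\Delta(S)\le\omega(S^*)$. The left side decreases with $S$ and the right side increases. At $S=16/15$ we have $S^*=91/33$ and
\[
\Delta(S)=\tfrac32\log\tfrac{20}{11}-\tfrac52\log\tfrac{91}{64}>0.0168,\qquad\omega(S^*)<0.0162.
\]
This is a contradiction.

(b) By scaling, let $g=(2\pi)^{-1}e^{-|v|^2/2}$, so that $j_g=1$, $P_g=\sqrt{\pi/2}$ and $E_g=4$. Let $\tau=7/6$ and $N=\tau^4(2\pi)^{-3/2}e^{-|\tau v-e_1|^2/2}$. This Maxwellian has ratio $1$ and mass flux $1$. If $M$ is the far field, then
\begin{align*}
\Phi[M|N]\le\Phi[f(0)|N]&\le\int_{v_1>0}v_1\Big(g\log\frac gN-g+N\Big)\\
&=\tfrac12\log2\pi-\tfrac32-4\log\tau+2\tau^2-\tau\sqrt{\pi/2}+j_-[N]<0.063+\omega(1)<0.19.
\end{align*}
On the other hand, Lemma~\ref{l:max}(b) gives $\Gamma(S,1)\ge\Gamma(7,1)$. The minimiser for $\Gamma(7,1)$ is the positive root $t_0=0.7169\ldots$ of $12t^2-8t/\sqrt7=4$, and $\Gamma(7,1)=0.274\ldots$. By Lemma~\ref{l:max}(a), $\Phi[M|N]\ge1-e^{-0.27}>0.23$, a contradiction.
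\end{proof}

\subsubsection{Assembling the proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and \ref{t:alt}]
In each case $S_0$ is $5/3$ times the square of the desired Mach number. We apply Proposition~\ref{p:limit} to one of the rules of Proposition~\ref{p:rules}. The properties listed there pass to the limit.

\emph{Evaporation.} Let $S_0\le3/5$ and use (L1,R1). We obtain a layer with data $g$ and far field $M^0$, whose ratio $S$ satisfies $\kappa(S)\le\kappa_0$. So either $S\le S_0$, or else $S_0>1/3$ and $S\ge S_0^*\ge7$.

Suppose that $S<S_0$. Then $\kappa(S)<\kappa_0$, which forces $\lambda=0$. As $M^0$ is subsonic, Proposition~\ref{p:limit}(c) and \eqref{eq:jump} give $M^1=M^0$. The layer at the right wall then contradicts Lemma~\ref{l:no}(a). Therefore $S=S_0$ whenever $S_0\le1/3$, that is, $m\le1/\sqrt5$. If $g$ is a Maxwellian at rest, Lemma~\ref{l:no}(b) gives $S=S_0$ for all $S_0\le3/5$, that is, $m\le3/5$.

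For optimality, note that an evaporation layer has $0<j\le j_g$, $0<E\le E_g$ and $P\ge P_g$. So its ratio satisfies $\kappa(S)\le j_gE_g/P_g^2$. If $g$ is the indicator function of a small ball around $e_1$, the right side is arbitrarily close to $1$. But $\kappa(S_0)>1$ for every $S_0>1/3$. This proves Theorem~\ref{t:main}(i).

Now let $S_0\le5/3$ and use (L1,R2). The far field $M^0$ has the same $j$ and $E$ as $N_{\alpha,\beta}$, and $\Phi[M^0|N_{\alpha,\beta}]\ge0$. By Lemma~\ref{l:max}(c), either $M^0=N_{\alpha,\beta}$ or $M^0$ is supersonic. This proves Theorem~\ref{t:alt}(a).

\emph{Subsonic condensation.} Let $N=M_{1,|u|,T}$ have ratio $S_0<5/3$, and put $j_0=j[N]$, $E_0=E[N]$. Use (L2,R1), and let $S$ be the ratio of $M^1$. Then $\kappa(S)\le\kappa_0$. By Proposition~\ref{p:limit}(d) and Lemma~\ref{l:max}(a), we also have $\Gamma(S,S_0)\le0$. The case $S_0>1/3$, $S\ge S_0^*$ is impossible, since Lemma~\ref{l:max}(b) would give $\Gamma(S,S_0)\ge\Delta(S_0)>0$. Hence $S\le S_0$.

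If $\lambda=0$, we have found a condensation layer with data $0$ and ratio at most $S_0$. This is excluded by Lemma~\ref{l:no}(a) when $|\Ma|\le4/5$, and by hypothesis in Theorem~\ref{t:alt}(b). So $\lambda>0$. Then $\kappa(S)=\kappa_0$, so $S=S_0$ and $M^1=N$. The mirror image $f$ is a layer with data $\lambda g$ and far field $M_{1,u,T}$. Consequently $\lambda^{-1}f(x/\lambda,v)$ is a layer with data $g$ and far field $M_{1/\lambda,u,T}$.

\emph{Supersonic condensation.} Define $N,j_0,E_0$ in the same way, now with $S_0>5/3$, and use (L2,R3). Let $M_\lambda$ be the resulting Maxwellian $M^1$, with ratio $S_\lambda$. As before, $\Gamma(S_\lambda,S_0)\le0$. By Lemma~\ref{l:max}(b), $\Gamma(S,S_0)>0$ for all $S\ge5/3$ other than $S_0$. So either $S_\lambda=S_0$, in which case $M_\lambda=N$, or $S_\lambda<5/3$. If the first case holds for all small $\lambda>0$, rescaling as above gives a layer for every large $\rho=1/\lambda$.

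Otherwise $S_{\lambda_n}<5/3$ along a sequence $\lambda_n\to0$. The bounds \eqref{eq:adm} and \eqref{eq:unif} are uniform in $\lambda$. Along a subsequence, $M_{\lambda_n}$ therefore converges to a Maxwellian $M$ whose ratio satisfies $S\le5/3$ and $\Gamma(S,S_0)\le0$. In particular $S<5/3$. By Lemma~\ref{l:comp}, the solutions on $(-\infty,0]$ converge along a further subsequence to a solution with data $0$. It has the fluxes of $M$ and satisfies $H\le H[M]$ everywhere. By \eqref{eq:jump}, its far field is $M$. This contradicts the hypothesis of Theorem~\ref{t:alt}(b), and that theorem is now proved.

Finally, let $\Ma\le-2$, so that $S_0\ge20/3$. Then
\[
\Gamma(1,S_0)=\min_{t>0}\Big\{t^2-4\log t+\tfrac12\big(\sqrt{S_0}-2t\big)^2\Big\}+\tfrac12\log S_0-\tfrac32\ge\tfrac12\log\frac{eS_0}{16}>0.
\]
Since $\Gamma(\cdot,S_0)$ increases on $(0,5/3)$, the limit above has $S<1$. This contradicts Lemma~\ref{l:no}(a), and Theorem~\ref{t:main}(iii) follows.
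\end{proof}

\section{Conclusion and open questions}\label{s:outlook}

We have shown that the hard-sphere half-space problem has solutions for incoming data of any size, in each of the three regimes seen in computations. The construction combines a Schauder argument for the frozen equation with bounds that are uniform in the width of the slab. It does not give the whole numerical picture, and the following questions remain.
\begin{itemize}
\item \textbf{Mach numbers near one.} For a wall Maxwellian, our results are conditional in the ranges $3/5<\Ma\le1$, $-1<\Ma<-4/5$ and $-2<\Ma<-1$, and we do not treat $\Ma=-1$. By Theorem~\ref{t:alt}, it would be enough to exclude supersonic evaporation, and subsonic flow into a wall which emits nothing. The constants in Lemma~\ref{l:no} can be improved, but we do not expect the entropy inequality alone to reach the sonic point.
\item \textbf{Zero mass flux.} Our lower bound on the density uses $j>0$, and our upper bound uses $E>0$. When both vanish, all Maxwellians at rest with the same pressure have the same fluxes, and a further estimate on the temperature is needed.
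\item \textbf{Uniqueness and rates.} The fixed point argument does not show that the free parameters determine the layer. Nor does it give a rate of convergence to the far field, or stability for the time-dependent equation.
\end{itemize}

\end{document}
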